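\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem*{Thm-A}{Theorem A}
\newtheorem*{Thm-B}{Theorem B}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\def\coh{{\rm coh}\mbox{-}}
\def\bbX{{\mathbb X}}
\def\bbL{{\mathbb L}}
\def\bbZ{{\mathbb Z}}
\def\bbC{{\mathbb C}}
\def\bbR{{\mathbb R}}
\def\bbH{{\mathbb H}}
\def\bfp{{\mathbf p}}
\def\cD{{\mathcal D}}
\def\cN{{\mathcal N}}
\def\cP{{\mathcal P}}
\def\cT{{\mathcal T}}
\def\ii{{\mathrm i}}
\def\ov{\overline}

\begin{document}
\title[Exponential periods and stability conditions]{Exponential periods and stability conditions on weighted projective lines}
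\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every connected component of a Bridgeland stability manifold is Stein. We use this to determine the stability manifold of a weighted projective line with three weights, of domestic or tubular type. It is biholomorphic to the big quantum cohomology, and the central charges are the exponential periods of the mirror family. The same argument identifies the stability manifold of any Dynkin quiver with the unfolding space of the corresponding simple singularity, as conjectured by Takahashi.
\end{abstract}

\maketitle

\section{Introduction}

The weighted projective lines of Geigle and Lenzing \cite{GL} fall into three classes: domestic, tubular and wild. Chen, Lin, Ruan and Zhang \cite{CLRZ} determined when one of them is obtained from another by equivariantization under a finite group of degree shifts. They showed that such relations respect the three classes, and listed them in the first two. All these symmetries act on one complex manifold, Bridgeland's space of stability conditions \cite{Br07}, and invariant stability conditions pass to the equivariant category \cite{MMS}. Our aim is to determine this manifold, together with the action of the degree shifts.

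Mirror symmetry predicts the answer. The stability manifold should be the Frobenius manifold of the mirror family, with the exponential periods of the primitive form as central charges. For Dynkin quivers this is a conjecture of Takahashi \cite{Ta05}. For weighted projective lines see \cite{STW}, and for the general expectation see \cite{Br09}. The prediction is known for $\mathbb P^1$ \cite{Ok,HL}, for the quiver $A_2$ \cite{BQS}, and in types $A$ and $\widetilde A$, which cover the lines with at most two weights \cite{HKK}. In these cases the periods are integrals on a flat surface, whose geodesics provide the stable objects. To our knowledge, only topological results were available in the other cases, such as contractibility for Dynkin quivers \cite{QW} and connectedness for acyclic quivers \cite{OW}.

We replace the flat surface by a general property of stability manifolds. Let $\cT$ be any triangulated category, with a homomorphism $K_0(\cT)\to K$ onto a lattice of finite rank. Let $\Stab(\cT)$ be the space of stability conditions $\sigma=(Z,\cP)$ with the support property with respect to $K$. Its tangent space $\Hom(K,\bbC)$ at $\sigma$ carries Bridgeland's norm
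$$\|W\|_\sigma=\sup\{|W(E)|/|Z(E)| : E \text{ is $\sigma$-semistable}\}.$$
Our first result is the following, see Theorem \ref{stein}.

\begin{Thm-A}
Every connected component of $\Stab(\cT)$ is a Stein manifold. Moreover, $\log\|W\|_\sigma$ is a plurisubharmonic function of $(\sigma,W)$.
\end{Thm-A}

Now let $\cD$ be one of the categories in the table below, and let $n$ be the rank of $K_0(\cD)$. Let $F_t\colon\bbC^3\to\bbC$, $t\in M$, be the universal unfolding of its mirror, with primitive form $\zeta$. Details are given in Section 4. The upper half-plane is denoted by $\bbH$.

\begin{center}
\smallskip
\begin{tabular}{|c|c|c|}
\hline
$\cD$ & type & $M$\\ \hline
$D^b({\rm mod}\,\bbC Q)$ & $Q$ a Dynkin quiver & $\bbC^n$\\ \hline
$D^b(\coh\bbX(\bfp))$ & domestic: $(2,2,p)$, $(2,3,3)$, $(2,3,4)$, $(2,3,5)$ & $\bbC^n$\\ \hline
$D^b(\coh\bbX(\bfp))$ & tubular: $(3,3,3)$, $(4,4,2)$, $(6,3,2)$ & $\bbC^{n-1}\times\bbH$\\ \hline
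\end{tabular}
\smallskip
\end{center}

\noindent In the last two rows, $M$ is also the big quantum cohomology of $\bbX(\bfp)$. The group $K_0(\cD)$ is identified with the lattice of Lefschetz thimbles of $F_t$. The main result is the following, see Theorem \ref{main}.

\begin{Thm-B}
There is a biholomorphism $\Phi\colon M\to\Stab(\cD)$ such that the central charge of $\Phi(t)$ is
$$Z_t(\gamma)=\int_\gamma e^{F_t}\zeta .$$
\end{Thm-B}

Together with \cite{HKK}, this settles all Dynkin quivers and all domestic weighted projective lines. As an application, the stability conditions fixed by a finite group of degree shifts are cut out by affine linear equations in the flat coordinates of $M$; see Proposition \ref{shifts}. We do not treat the tubular type $(2,2,2,2)$ or the wild types.

Let us indicate the proof of Theorem B. When the critical values of $F_t$ are far apart, $Z_t$ is the central charge of a stability condition glued from an exceptional collection. This link between the asymptotics of periods and glued stability conditions is due to Halpern-Leistner \cite{HL}. The difficulty is to continue into the interior of $M$, where the periods have zeros. Theorem A allows us to do so by the Hartogs phenomenon. Only collisions of two critical values need to be examined, and they are governed by Bessel functions. The maximum principle in Theorem A also gives a uniform Lipschitz bound, from which we deduce that $\Phi$ is proper.

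The sections are arranged as follows. Section 2 collects background material, and Section 3 contains the proof of Theorem A. In Section 4 we describe the mirror families and attach exceptional objects to their critical points. The map $\Phi$ is constructed in Section 5. In Section 6 we prove that it is bijective and study the degree shifts.

\section{Weighted projective lines and stability conditions}

This section fixes notation and records some standard facts. The base field is $\bbC$.

\subsection{Weighted projective line}

Let $\bfp=(p_1,p_2,p_3)$ with all $p_i\geq2$, and put $\chi_\bfp=\sum_i 1/p_i-1$. The line $\bbX(\bfp)$ is \emph{domestic} if $\chi_\bfp>0$ and \emph{tubular} if $\chi_\bfp=0$. The string group
$$\bbL(\bfp)=\langle \vec x_1,\vec x_2,\vec x_3\mid p_1\vec x_1=p_2\vec x_2=p_3\vec x_3=:\vec c\,\rangle$$
is an abelian group which acts on $\coh\bbX(\bfp)$ by degree shifts. Let $\mathfrak S_\bfp$ be the group of permutations of equal weights.

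Throughout, $\cD$ is a category from the table in the introduction, $K=K_0(\cD)$, and $\chi$ is the Euler form. The symmetrization $(-,-)$ of $\chi$ is positive semidefinite. Its radical has rank $0$, $1$ or $2$ in the Dynkin, domestic or tubular case respectively. We use the following facts.
\begin{itemize}
\item[(D1)] An exceptional object is determined by its class up to even shift. For an exceptional pair $(E,F)$, the space $\Hom^\bullet(E,F)$ is concentrated in one degree. Any two full exceptional collections are related by mutations and shifts \cite{CB,Me}.
\item[(D2)] For $\bbX(\bfp)$ the map $\Aut(\cD)\to\Aut(K,\chi)$ is surjective, and its kernel consists of the even shifts. In the domestic case $\Aut(K,\chi)/\{\pm1\}=\bbL(\bfp)\rtimes\mathfrak S_\bfp$ \cite{LM}.
\end{itemize}

The right mutation $R_FE$ is the cocone of $E\to\Hom^\bullet(E,F)^*\otimes F$. Its class is $[E]-([E],[F])[F]$. Let $(A_0,A_1)$ be an exceptional pair with $\Hom^\bullet(A_0,A_1)=\bbC^k$ in degree zero, where $k\geq1$. It extends to a sequence of such pairs $(A_j,A_{j+1})$, $j\in\bbZ$, with triangles
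\begin{equation}\label{helix}
A_{j}\longrightarrow A_{j+1}^{\oplus k}\longrightarrow A_{j+2}\longrightarrow A_j[1].
\end{equation}
Thus $R_{A_{j+1}}A_j=A_{j+2}[-1]$. If $k=1$, then $A_{j+3}=A_j[1]$. If $k=2$, the pair generates a copy of $D^b(\coh\mathbb P^1)$ in which $A_j=\mathcal O(j)$.

\subsection{Stability condition}

Let $\cT$ be arbitrary. We call $\pi$ times a phase an \emph{argument}. For $E\neq0$, let $\theta^+_\sigma(E)$ and $\theta^-_\sigma(E)$ be the largest and the smallest argument of its Harder--Narasimhan factors $E_i$, and let $m_\sigma(E)=\sum|Z(E_i)|$ be its mass. Then $\|W\|_\sigma=\sup_{E\ne0}|W(E)|/m_\sigma(E)$. Put
$$d(\sigma,\tau)=\sup_{E\neq0}\max_\pm|\theta^\pm_\sigma(E)-\theta^\pm_\tau(E)|.$$
It suffices to take the supremum over $\tau$-semistable objects. Two stability conditions with the same central charge and $d<\pi$ coincide. For these facts see \cite[Lemmas 6.1 and 6.4]{Br07}. For $a\in\bbC$, the stability condition $\sigma\cdot a$ has central charge $e^aZ$ and arguments increased by $\im a$.

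A \emph{lift} of a map to $\Hom(K,\bbC)$ is a continuous map to $\Stab(\cT)$ with these central charges. Since $\sigma\mapsto Z$ is a local biholomorphism, a lift on a connected space is determined by one value. If all paths in a continuous family lift, with continuously varying initial points, then the lifts vary continuously.

The norms $\|\cdot\|_\sigma$ define a length metric on each component of $\Stab(\cT)$. The word Lipschitz will refer to this metric.

\begin{lem}\label{local}
\begin{itemize}
\item[(1)] If $r=\|W\|_\sigma\leq1/4$, there is a stability condition $\tau=\sigma+W$, continuous in $(\sigma,W)$, with central charge $Z+W$ and $d(\sigma,\tau)\leq\arcsin r$. For $\sigma$-semistable $E$,
\begin{equation}\label{mass}
m_\tau(E)\leq|Z(E)+W(E)|/\sqrt{1-r^2}.
\end{equation}
\item[(2)] For fixed $E\ne0$ and $W\neq0$, the functions $\theta^\pm_\sigma(E)$, $\log m_\sigma(E)$ and $\log\|W\|_\sigma$ are $1$-Lipschitz.
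\item[(3)] Closed balls for the length metric are compact.
\end{itemize}
\end{lem}

\begin{proof}
The existence of $\tau$ is \cite[Theorem 7.1]{Br07}; the radius is uniform by \cite[Lemma 4.5]{Br08}. The $\tau$-factors of a $\sigma$-semistable $E$ have arguments within $\arcsin r$ of that of $E$, which gives (\ref{mass}). In the same way, $|Z(E)+W(E)|\geq(\sqrt{1-r^2}-r)\,m_\sigma(E)$ for $\tau$-semistable $E$. Mass is subadditive on triangles \cite{Ik}. Hence, for every $E\neq0$,
$$\sqrt{1-r^2}-r\ \leq\ m_\tau(E)/m_\sigma(E)\ \leq\ (1+r)/\sqrt{1-r^2}.$$
Letting $r\to0$ along a path gives (2). The same bounds show that the compact set $\{\sigma+W:\|W\|_\sigma\leq1/4\}$ contains the ball of radius $1/8$ about $\sigma$. So the metric is complete, and (3) is the Hopf--Rinow theorem.
\end{proof}

\subsection{Gluing}

The next lemma is an easy case of the construction in \cite{CP}.

\begin{lem}\label{glue}
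Let $\cD=\langle\cD_1,\dots,\cD_r\rangle$ be a semiorthogonal decomposition, and let $\sigma_a=(Z_a,\cP_a)\in\Stab(\cD_a)$. Assume $\Hom(\cP_a(\phi),\cP_b(\phi'))=0$ whenever $a<b$ and $\phi'\leq\phi+2$. Then $\cP(\phi)=\bigoplus_a\cP_a(\phi)$ defines a stability condition $\sigma$ on $\cD$, continuous in the $\sigma_a$, and $\|W\|_\sigma=\max_a\|W|_{\cD_a}\|_{\sigma_a}$.
\end{lem}

\begin{proof}
Every object has a filtration whose factors are semistable in the blocks $\cD_a$, in the right order within each block. Two adjacent factors from different blocks which are in the wrong order have no extension, so they can be interchanged. This produces Harder--Narasimhan filtrations. The rest is immediate.
\end{proof}

We say that $\sigma$ is \emph{glued} from the $\sigma_a$. Only blocks of rank one and two will occur. On the block generated by an exceptional object $E$, a stability condition is a number $w=\log Z(E)\in\bbC$, whose imaginary part is the argument of $E$.

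Let $(A_0,A_1)$ be as in (\ref{helix}), and let $w_0,w_1\in\bbC$ satisfy $h=\im(w_1-w_0)>0$. By \cite[Sections 3 and 4]{Ma}, there is a unique stability condition $\sigma(A_0,A_1;w_0,w_1)$ on $\langle A_0,A_1\rangle$ in which $A_j$ is stable with $\log Z(A_j)=w_j$. If $h>\pi$, only the shifts of $A_0$ and $A_1$ are stable. If $h\leq\pi$, one of its hearts is the category of representations of the $k$-Kronecker quiver, with simple objects $A_0[1]$ and $A_1$. The following properties are immediate.
\begin{itemize}
\item[(R1)] If $h<\pi$, then $A_2$ is stable, with argument between $\im w_1$ and $\im w_0+\pi$.
\item[(R2)] If $h\geq\pi/5$, then $\|W\|\leq4\max_{j=0,1}|W(A_j)/Z(A_j)|$.
\item[(R3)] A semistable object is an iterated extension of shifts of $A_0$ and $A_1$ whose arguments are within $\pi$ of its own.
\end{itemize}
By (R3), Lemma \ref{glue} applies to blocks of a given exceptional collection as soon as the arguments in each block exceed those in the previous blocks by a large enough constant.

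\section{Holomorphic convexity of stability manifolds}

In this section $\cT$ is arbitrary, and we prove Theorem A. Let $\Delta$ be the open unit disc.

\subsection{A Schwarz lemma}

\begin{lem}\label{psh}
For $E\neq0$, the functions $\theta^+_\sigma(E)$ and $-\theta^-_\sigma(E)$ are plurisubharmonic on $\Stab(\cT)$.
\end{lem}

\begin{proof}
Let $A$ be the first Harder--Narasimhan factor of $E$ at $\sigma$. For $\tau$ near $\sigma$, all $\tau$-factors of $A$ lie above those of the cone of $A\to E$. Hence
$$\theta^+_\tau(E)=\theta^+_\tau(A)\geq\arg Z_\tau(A),$$
with equality at $\tau=\sigma$. The right-hand side is pluriharmonic, so the continuous function $\theta^+(E)$ satisfies the sub-mean inequality on small discs centred at $\sigma$. The other case is dual.
\end{proof}

\begin{lem}\label{schwarz}
For each $\Theta>0$ there is a constant $C(\Theta)$ with the following property. Let $f\colon\Delta\to\Stab(\cT)$ be holomorphic, with central charge $Z_x$, and assume $d(f(x),f(x'))\leq\Theta$ for all $x,x'$. Then
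$$(1-|x|)\,\|\partial_xZ_x\|_{f(x)}\leq C(\Theta).$$
\end{lem}

\begin{proof}
We rescale as in Brody's lemma \cite{Bro}. We may assume that $f$ is holomorphic near $\ov\Delta$. Put $\lambda(x)=\|\partial_xZ_x\|_{f(x)}$, and let $(1-|x|)\lambda(x)$ attain its maximum $2R$ at $x_0$. Assume $R\geq1$. In the coordinate $y=\lambda(x_0)(x-x_0)$, the map $f$ is $2$-Lipschitz on $|y|\leq R$, and its derivative at $y=0$ has norm $1$.

Choose $E$, semistable at $y=0$, such that $h(y)=Z_y(E)/Z_0(E)$ satisfies $|h'(0)|\geq1/2$. By Lemma \ref{local}, $|h(y)|\leq e^{2|y|}$. So $h(y)=1+h'(0)y+O(|y|^2)$ with an absolute constant. Put
$$v(y)=\theta^+_y(E)-\theta^+_0(E),\qquad \mu(r)=\max_{|y|=r}v(y).$$
Then $v(y)\leq2|y|$, and $v(y)\geq\arg h(y)$ for $|y|\leq1/4$. Hence there is an absolute constant $r_0<1$ with $\mu(r_0)\geq r_0/4$, while $\mu(r_0/16)\leq r_0/8$. By Lemma \ref{psh}, $\mu$ is a convex function of $\log r$. Therefore
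$$\Theta\geq\mu(R)\geq\frac{r_0}{8}\cdot\frac{\log(R/r_0)}{\log16},$$
which bounds $R$.
\end{proof}

\subsection{Filling discs}

\begin{prop}\label{discs}
Let $Z\colon[0,1]\times\ov\Delta\to\Hom(K,\bbC)$ be continuous, and holomorphic on each $\{s\}\times\Delta$. Then any lift of $Z$ on $(\{0\}\times\ov\Delta)\cup([0,1]\times\partial\Delta)$ extends to $[0,1]\times\ov\Delta$.
\end{prop}

\begin{proof}
By compactness and Lemma \ref{local} (1), the lift extends to $[0,1]\times\{\rho\leq|x|\leq1\}$ for some $\rho<1$. For the same reason, the set of $s_1$ such that it extends over $[0,s_1]\times\ov\Delta$ is open in $[0,1]$.

Suppose that we have lifts $f_s$ on $\ov\Delta$ for all $s<s_1$, and put $\tau=f_0(0)$. There is a $\Theta$, independent of $s$, with $d(f_s(x),\tau)\leq\Theta$ for $x\in\partial\Delta$. Apply Lemma \ref{psh} and the maximum principle to each $\tau$-semistable object. This gives the same bound for all $x\in\Delta$. By Lemma \ref{schwarz}, the $f_s$ are uniformly Lipschitz on $|x|\leq\rho$. By Lemma \ref{local} (3), their images lie in one compact set. On this set the norms $\|\cdot\|_\sigma$ are uniformly equivalent, so Lemma \ref{local} (1) continues the lift to $s=s_1$.
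\end{proof}

\subsection{The norm as a distance to the boundary}

\begin{lem}\label{radius}
Let $\sigma=(Z,\cP)$ and $W\neq0$. The supremum of the radii $R$ for which $x\mapsto Z+xW$ has a lift $\sigma_x$ on $|x|\leq R$ with $\sigma_0=\sigma$ equals $1/\|W\|_\sigma$.
\end{lem}

\begin{proof}
Put $\rho(x)=1/\|W\|_{\sigma_x}$ along a lift. By Lemma \ref{local} (2), $|d\rho|\leq|dx|$. So along a ray $\rho(x)\geq\rho(0)-|x|$, and the lifted ray has finite length on $|x|\leq R$ if $R<\rho(0)$. By completeness all these rays lift, and hence so does the disc.

Conversely, assume that the disc $|x|\leq R$ lifts, and let $x$ be an interior point. For small $\epsilon>0$ choose a $\sigma_x$-semistable $E$ with $|Z_x(E)/W(E)|\leq\rho(x)+\epsilon^2$. Move $x$ by the distance $\epsilon$ towards the zero of $Z_x(E)$, to a point $x'$. By (\ref{mass}),
$$\rho(x')\leq m_{\sigma_{x'}}(E)/|W(E)|\leq\rho(x)-\epsilon+O(\epsilon^2).$$
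So for $0<\kappa<1$, the function $\rho(x)+\kappa|x|$ attains its minimum on $|x|=R$. It follows that $\rho(0)\geq\kappa R$.
\end{proof}

\begin{thm}\label{stein}
Every connected component of $\Stab(\cT)$ is Stein, and $\log\|W\|_\sigma$ is plurisubharmonic in $(\sigma,W)$.
\end{thm}

\begin{proof}
Let $f$ be a holomorphic map from a Hartogs figure to $\Stab(\cT)$. Its central charge extends to the polydisc. Each vertical disc of the polydisc is the end of a family of vertical discs which starts inside the figure and keeps its boundary there. So $f$ extends by Proposition \ref{discs}. An unramified Riemann domain over $\bbC^n$ with this extension property is Stein, by the theorem of Oka and Docquier--Grauert \cite{DG}.

Next let $(f(x),W_x)$ be holomorphic near $\ov\Delta$, with $\|W_x\|_{f(x)}<1$ on $\partial\Delta$. Let $|a|\leq1$. By Lemma \ref{radius}, $Z_x+saW_x$ lifts for $(s,x)\in[0,1]\times\partial\Delta$. By Proposition \ref{discs} it lifts for all $x$. Using Lemma \ref{radius} again, we get $\|W_x\|_{f(x)}\leq1$ on $\Delta$. This maximum principle applies to $e^{P(x)}W_x$ for every polynomial $P$. Hence $\log\|W_x\|_{f(x)}$ is subharmonic.
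\end{proof}

\section{Exponential periods and exceptional collections}

In this section we return to $\cD$. We state the known results on its mirror which we need, and then prepare the construction of $\Phi$.

\subsection{The mirror family}\label{facts}

In the Dynkin case, $F_t$ is the weighted homogeneous universal unfolding of the simple singularity of the same type, and $\zeta=dX=dX_1dX_2dX_3$. In the domestic case,
$$F=\sum_{i=1}^3\Big(X_i^{p_i}+\sum_{j=1}^{p_i-1}s_{ij}X_i^j\Big)-e^{-\xi}X_1X_2X_3+s_0,\qquad\zeta=e^{-\xi}dX,$$
with $(s_0,s_{ij},\xi)\in M=\bbC^n$. In the tubular case, $F_t$ is the universal unfolding of the marked simple elliptic singularity $\widetilde E_6$, $\widetilde E_7$ or $\widetilde E_8$ over $M=\bbC^{n-1}\times\bbH$; see \cite{HR}. Here $\zeta$ is $dX$ divided by the period of a primitive integral cycle of the elliptic curve.

In each case $\zeta$ is a primitive form \cite{Sa,IST}. It makes $M$ a Frobenius manifold of some conformal dimension $d$, with product $\circ$, metric $\eta$ and unit $e=\partial/\partial t_0$. We always regard $M$ as a convex domain in $\bbC^n$ by means of flat coordinates $t_a$, and write $\partial_a=\partial/\partial t_a$. Let $\varphi_z$ be the Euler flow at time $\log z$. It multiplies the critical values $u_1,\dots,u_n$ of $F_t$ by $z$. For real $z>0$ put $Z^z_t=Z_{\varphi_z(t)}$.

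\begin{itemize}
\item[(P1)] The periods $Z(\gamma)$, $\gamma\in H_3(\bbC^3,\re F_t\ll0)$, span the solutions of
$$eZ=Z,\qquad\partial_a\partial_bZ=(\partial_a\circ\partial_b)Z.$$
So $t\mapsto Z_t$ is a local biholomorphism \cite{Sa,IST}.

\item[(P2)] The critical set $\mathcal C\subset\bbC^3\times M$ is smooth and finite of degree $n$ over $M$, and $F$ is versal at every set of critical points \cite{He,HR,IST}. Moreover $\mathcal C$ is contractible. In the domestic case one solves for the $s_{i1}$, and in the other cases one uses the Euler flow.

\item[(P3)] The lattice of thimbles can be identified with $K$ so that a distinguished basis is the class of a full exceptional collection, and the intersection form is $-(-,-)$ \cite{AGV,Ta10,ET}. The order convention is immaterial, since $\cD\simeq\cD^{\rm op}$.

\item[(P4)] In the domestic and tubular cases, $M$ is the big quantum cohomology of $\bbX(\bfp)$ \cite{IST,ST,KS,MR}. Its flat coordinates are $t_0$, the twisted sector coordinates $t_{ij}$ and the coordinate $\xi$ of the point class. They are unrestricted, except that $\re\xi<0$ in the tubular case. The flow $\varphi_z$ scales $t_0$ and $t_{ij}$ with positive weights, and scales $q=e^\xi$ with weight $\chi_\bfp$. The structure constants are holomorphic in $(t_0,t_{ij},q)$, also at $q=0$.

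\item[(P5)] In the tubular case, $G=\Aut(K,\chi)$ acts on $M$ by isomorphisms of the unfolding. It acts on $\bbH$ through its action on the radical, as the full modular group. It multiplies $\zeta$ by the corresponding automorphy factor, and it contains $g\colon\xi\mapsto\xi+2\pi\ii$, with factor $1$ \cite{GH,HR,MR}.
\end{itemize}

In the domestic case let $G\cong\bbL(\bfp)\rtimes\mathfrak S_\bfp$ be the evident group of symmetries of $F$. Here $\vec x_i$ multiplies $X_i$ by $e^{2\pi\ii/p_i}$ and adds $2\pi\ii/p_i$ to $\xi$, so that $\vec c$ acts as $g$. In the Dynkin case let $G$ be trivial. In all cases $\alpha\in G$ commutes with the Euler flow, permutes the distinguished bases, and satisfies
\begin{equation}\label{sym}
Z_{\alpha t}(\alpha\gamma)=j_\alpha(t)Z_t(\gamma).
\end{equation}
The factor $j_\alpha$ is a nowhere vanishing function of $\xi$, and equals $1$ outside the tubular case.

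Let $\ov M$ be the domain with coordinates $(t_0,t_{ij},q)$, and let $B=\{q=0\}$. Thus $M/\langle g\rangle=\ov M\setminus B$. In the Dynkin case put $\ov M=M$, $B=\emptyset$ and $g=1$.

\subsection{Walls and collisions}

Let $\Sigma\subset M$ be the hypersurface where two critical values coincide. Off $\Sigma$ the $u_i$ are local coordinates. Let $M^0$ be the set where the $\im u_i$ are pairwise distinct, and there number them increasingly. A \emph{simple wall} is a locus in $M\setminus\Sigma$ where exactly one pair has equal imaginary parts. Let $M^1$ be the union of $M^0$ and the simple walls. Its complement has real codimension two, so $M^1$ meets every connected open set in a connected set.

For $t\in M^0$, the thimbles $\gamma_i$ over the rays $u_i-\bbR_{\geq0}$ form a distinguished basis. The method of stationary phase gives
\begin{equation}\label{asym}
Z^z_t(\gamma_i)=z^{-d/2}\,\psi_i(t)\,e^{zu_i(t)}\,(1+O(1/z))\qquad(z\to\infty).
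\end{equation}
Here $\psi_i^2=\eta(e_i,e_i)\neq0$ up to a common constant, and the $e_i$ are the primitive idempotents.

Approach a simple wall from the side where the pair $u_i,u_{i+1}$ concerned has $\re u_i>\re u_{i+1}$. On crossing, $(\gamma_i,\gamma_{i+1})$ is replaced by
$$\big(\gamma_{i+1},\ \gamma_i-(\gamma_i,\gamma_{i+1})\gamma_{i+1}\big).$$
Formula (\ref{asym}) holds for both bases, uniformly near each point of the wall. This Picard--Lefschetz formula is the formula for right mutation. By (P3), the $\gamma_i$ are therefore the classes of a full exceptional collection for every $t\in M^0$.

By versality, a general point of $\Sigma$ has $n-1$ distinct critical values and is of one of two kinds. Let $x$ be a local equation of $\Sigma$, and let $u,u'$ be the colliding values, with thimbles $\gamma,\gamma'$. At a \emph{Maxwell point}, $(\gamma,\gamma')=0$, and all $u_i$ and $\log\psi_i$ are holomorphic. At a \emph{caustic point}, $|(\gamma,\gamma')|=1$, and with $m=3$ we have
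\begin{equation}\label{collision}
(u'-u)^2=x^m\cdot\text{unit},\qquad\psi^2\sim-\psi'^2\sim x^{-1/2}\cdot\text{unit}\qquad(x\to0).
\end{equation}
The remaining $u_i$ and $\log\psi_i$ are holomorphic. The divisor $B$ supplies a third kind of collision.

\begin{lem}\label{boundary}
\begin{itemize}
\item[(1)] The unordered critical values extend continuously to $\ov M$. If they all coincide at a point with $t_0=0$, then this point is fixed by the Euler flow.
\item[(2)] At a general point of $B$ there are $n-1$ distinct critical values. The colliding ones satisfy {\rm(\ref{collision})} with $x=q$ and $m=1$, and $|(\gamma,\gamma')|=2$. The remaining $u_i$ and $\log\psi_i$ are holomorphic.
\item[(3)] Fix $z$, $t_0$ and the $t_{ij}$. As $q\to0$ with bounded argument, $Z^z$ and the $\partial_aZ^z$ grow at most like a power of $|\log q|$.
\end{itemize}
\end{lem}

\begin{proof}
The $u_i$ are the eigenvalues of multiplication by the Euler field, so they extend by (P4). Let $P=\partial/\partial\xi$. On $B$, the divisor equation gives $P\circ P=0$, and $P$ is an eigenvector with eigenvalue $t_0$. The degree zero invariants of twisted sectors are local at the three orbifold points. So the contribution of the $i$-th point can be read off from the line with the single weight $p_i$. The mirror of that line is $t_0+f_i(X)+q/X$, where $f_i$ is monic of degree $p_i$ with $f_i(0)=0$, and the coefficients of $f_i$ are coordinates on the space of the $t_{ij}$ \cite{MT}. Hence on $B$ the numbers $u_i-t_0$ are $0$, $0$ and the critical values of $f_1,f_2,f_3$. In general $n-1$ of them are distinct. They all vanish only if $f_i=X^{p_i}$ for each $i$. This proves (1) on $B$.

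If all critical values coincide at a point of $M$, there is only one critical point, because the Gram matrix of a distinguished basis is indecomposable. Its Milnor lattice is $K$. In the Dynkin and tubular cases, the $\mu$-constant stratum in $\{t_0=0\}$ is the fixed locus of the flow. The domestic case cannot occur, since a semidefinite Milnor lattice has a radical of rank $0$ or $2$ \cite{AGV}. This proves (1).

Near a general point of $B$, let $e'$ be the idempotent of the two-dimensional factor belonging to $u,u'$, and put $P'=P\circ e'$. Then $P-P'=O(q)$, and $P'\circ P'=aP'+be'$ with $a,b=O(q)$. We have
$$\eta(P,e)=1,\qquad\eta(P,P)=0,\qquad\eta(P\circ P,P)=qI+O(q^2),$$
where $I=t_{11}t_{21}t_{31}+\cdots\neq0$ is the degree one part of the potential. Thus $b=qI+O(q^2)$, and $P$ has eigenvalues $\pm\sqrt{qI}+O(q)$ on this factor. These eigenvalues are $\partial_\xi u$ and $\partial_\xi u'$. Moreover $\eta(e',e)$ is bounded and $\eta(P',e)=1+O(q)$. Together these facts give (\ref{collision}).

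By (P1), the differentials of the periods satisfy an equation in $q$ with a simple pole at $q=0$ and nilpotent residue $P\circ$. This proves (3), and shows that $g$ is unipotent on $K$. A small loop around $B$ crosses one wall between $u$ and $u'$. So the trace of $g$ on $\bbZ\gamma+\bbZ\gamma'$ is $\pm(\gamma,\gamma')$, and it must be $2$.
\end{proof}

A \emph{simple collision} is a Maxwell point, a caustic point or a point of $B$ as in Lemma \ref{boundary} (2), at which the $n-1$ critical values have distinct imaginary parts. The Euler flow at complex times rotates the critical values. So the remaining points of $\Sigma$ and $B$ form a set of real dimension at most $2n-3$.

\subsection{Labels of critical points}

A class determines an exceptional object only up to shift, so we must choose the shifts coherently.

\begin{defn}
Let $t\in M^0$. A \emph{label} of the $i$-th critical point is a pair $(E,b)$, where $E$ is exceptional, $[E]=\pm\gamma_i$ and $e^b=\pm\psi_i(t)$, with the same sign. We identify $(E,b)$ with $(E[1],b+\pi\ii)$.
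\end{defn}

The labels of a critical point form a $\bbZ$-torsor under $b\mapsto b+2\pi\ii$. We continue labels across a simple wall, in the direction described above, by replacing $E_i$ by $R_{E_{i+1}}E_i$ and keeping all $b$'s continuous.

\begin{prop}\label{labels}
There is a continuous choice of labels over $M^1$. It is unique up to adding the same multiple of $2\pi\ii$ to all $b$'s.
\end{prop}

\begin{proof}
Mutations satisfy the braid relations. So the labels form a $\bbZ$-torsor over the part $\mathcal C'$ of $\mathcal C$ lying over $M\setminus\Sigma$. By (P2), $\mathcal C'$ is connected, and $H_1(\mathcal C',\bbZ)$ is generated by small loops around the components of $\mathcal C\setminus\mathcal C'$. We may take these loops near simple collisions. The monodromy is clearly trivial for a critical point which does not take part in the collision. It is trivial at a Maxwell point, since there the two objects are orthogonal by (D1).

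There remains the loop around the ramification divisor. It goes twice around the caustic, and $u'-u$ makes three full turns. Use the notation (\ref{helix}) with $k=1$. In each full turn the object of a critical point is mutated once, from $A_j$ to $A_{j+2}[-1]$. So $A_0$ returns as $A_6[-3]=A_0[-1]$. By (\ref{collision}), $b$ returns as $b-\pi\ii$. This is the same label.
\end{proof}

Fix such a choice $(E_i,b_i)$. For $t\in M^0$ and large $z$, let $w_i$ be the branch of $\log Z^z_t(E_i)$ with
\begin{equation}\label{w}
w_i=zu_i+b_i-\tfrac d2\log z+O(1/z).
\end{equation}
The differences $\im(w_{i+1}-w_i)$ tend to infinity. So Lemma \ref{glue} gives a glued stability condition $\sigma_z(t)$ with central charge $Z^z_t$. It is defined on any compact subset of $M^0$ for all large $z$, and $\sigma_z(\varphi_at)=\sigma_{az}(t)$.

Let $\alpha\in G$. By (D2), its action on $K$ comes from an autoequivalence $\hat\alpha$. Transporting the labels by $\alpha$, $\hat\alpha$ and a branch of $\log j_\alpha$ gives another continuous choice. By the uniqueness in Proposition \ref{labels}, we can adjust $\hat\alpha$ by an even shift so that
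\begin{equation}\label{equiv}
\sigma_z(\alpha t)=\hat\alpha\,\sigma_z(t)\cdot\log j_\alpha(t).
\end{equation}
When $j_\alpha=1$ we take $\log j_\alpha=0$. In particular, $\hat g$ carries the labels at $t$ to the labels at $gt$.

\subsection{Two models of rank two}

Let $\cN=\langle A_0,A_1\rangle$ with $k=1$ or $k=2$. Write $k=2\cos\pi\nu$ with $\nu=1/3$ or $\nu=0$. For $y$ in the universal cover of $\bbC^*$, put
$$Y_y(A_j)=y^\nu K_\nu(ye^{-j\pi\ii}),$$
where $K_\nu$ and $I_\nu$ denote the modified Bessel functions. We use three facts from \cite[\S3.71, \S7.23, \S15.7]{Wa}. First,
\begin{equation}\label{bessel}
K_\nu(ye^{\mp\pi\ii})=e^{\pm\nu\pi\ii}K_\nu(y)\pm\pi\ii\,I_\nu(y).
\end{equation}
Second, $K_\nu(y)\sim\sqrt{\pi/2y}\,e^{-y}$ as $y\to\infty$ in $|\arg y|\leq\pi$. Third, $K_\nu$ has no zero in this sector.

By (\ref{bessel}) and (\ref{helix}), $Y_y$ is a homomorphism on $K_0(\cN)$. On $|\arg y-j\pi|\leq\pi$, let $v_j$ be the branch of $\log Y_y(A_j)$ with
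\begin{equation}\label{v}
v_j=-(-1)^jy+(\nu-\tfrac12)\log y+\tfrac{j}{2}\pi\ii+\tfrac12\log\tfrac\pi2+o(1)\qquad(y\to\infty).
\end{equation}
The next lemma is the known rank two case \cite{Ok,BQS,HKK,HL}, in the form in which we need it.

\begin{lem}\label{model}
There is a lift $\beta_y$ of $Y_y$ with $\beta_y=\sigma(A_j,A_{j+1};v_j,v_{j+1})$ on each sector $j\pi\leq\arg y\leq(j+1)\pi$. If $k=1$, it is a holomorphic function of $y^{2/3}\in\bbC$. If $k=2$ and $|y|$ is small, then the stable objects are the shifts of the $A_j$ and of the skyscraper sheaves. The former have mass at least $\frac12|\log|y||$, and the mass of the latter tends to $\pi$ as $y\to0$.
\end{lem}

\begin{proof}
Consider the harmonic function $h=\im(v_{j+1}-v_j)$ on the sector. By (\ref{bessel}), $Y_y(A_{j+1})/Y_y(A_j)$ lies in the upper half-plane on both boundary rays. At infinity $h=\pi/2+2|\im y|+o(1)$. Hence $0<h<\pi$ on both rays. Since $h$ is bounded near $0$, it is positive on the whole sector. So $\beta_y$ is defined there. By (R1), the definitions agree on the common rays.

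If $k=1$, then $v_{j+3}(ye^{3\pi\ii})=v_j(y)+\pi\ii$ and $A_{j+3}=A_j[1]$. So $\beta_y$ depends only on $y^{2/3}$. It extends over $0$, where the $v_j$ converge and $h\to\pi/3$.

If $k=2$, then $K_0(y)=-\log y+O(1)$ near $0$, so $h<\pi$ for small $y$. Thus the stable objects are those of $\mathbb P^1$. A skyscraper sheaf has central charge $\pi\ii I_0(y)$, and the mass estimates follow.
\end{proof}

\section{From exponential periods to stability conditions}

In this section we construct $\Phi$. We first lift $Z^z$ near any given point for all large $z$, and then use the Euler flow.

\subsection{Good neighborhoods}

\begin{defn}
A convex open set $V\subset M$ is \emph{good} if there is a constant $C$ such that, for all large $z$, the map $Z^z$ has a lift $\sigma^V_z$ on $V$ with the following properties:
\begin{itemize}
\item[(G1)] for each $t\in V\cap M^0$ we have $\sigma^V_z(t)=\sigma_z(t)$ when $z$ is large, depending on $t$;
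\item[(G2)] $\|\partial_aZ^z_t\|_{\sigma^V_z(t)}\leq Cz$ for all $t\in V$ and all $a$.
\end{itemize}
A point of $M$ is \emph{good} if it lies in a good set. A point of $B$ is \emph{good} if it has a neighborhood whose preimage in $M$ is good.
\end{defn}

For large $z$, the lifts on two good sets agree on their intersection, which is convex. So on a compact set of good points they patch together for large $z$. We again write $\sigma_z$ for the result.

\begin{lem}\label{walls}
Every point of $M^1$ is good.
\end{lem}

\begin{proof}
By (\ref{w}) and Cauchy's estimates, $\partial_aw_i=O(z)$. So points of $M^0$ are good by Lemma \ref{glue}.

Near a point of a simple wall, we treat the two objects concerned as one block. If they are orthogonal, there is nothing to do. Otherwise let $(A_0,b)$ and $(A_1,b')$ be their labels on the side from which we cross. On the other side the labels are $(A_1,b')$ and $(A_2,b+\pi\ii)$. The corresponding functions $w_0,w_1,w_2$ of (\ref{w}) are defined on a whole neighborhood, and $w_2=w_0+\pi\ii+o(1)$. Put $h=\im(w_1-w_0)$. Take $\sigma(A_0,A_1;w_0,w_1)$ where $h>\pi/4$, and $\sigma(A_1,A_2;w_1,w_2)$ where $h<3\pi/4$. They agree on the overlap by (R1). Now glue with the other objects. Property (G1) is clear, and (G2) follows from (R2).
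\end{proof}

Since $V\cap M^1$ is connected, it suffices from now on to check (G1) at one point.

\begin{lem}\label{simple}
Every simple collision is good.
\end{lem}

\begin{proof}
Take coordinates $(x,s)$ centred at the point, where $x$ is an equation of $\Sigma$, or $x=q$. We work on a polydisc of small radius $\epsilon$, or on its preimage in $M$. The objects of the two colliding critical points generate a fixed subcategory $\cN$. The other $n-2$ objects are constant. We shall compare $Z^z$ with the central charge of an explicit glued family $\tau_z$.

Give each of the other objects the value $zu_i+b_i-\frac d2\log z$. At a Maxwell point do the same for the two colliding objects, which are orthogonal.

In the remaining cases, let $(A_0,b)$ and $(A_1,b')$ be the labels of $u$ and $u'$ in a sector where $\im u<\im u'$. By (\ref{collision}), $b'-b=\kappa\pi\ii+o(1)$ as $\epsilon\to0$, with $\kappa\in\frac12+\bbZ$. In the next sector the labels are $(A_1,b')$ and $(A_2,b+\pi\ii)$, so $\kappa$ is replaced by $1-\kappa$. A circuit around $x=0$ crosses $m$ walls, and $m$ is odd. It returns the same labels at a caustic point, and their images under $\hat g$ at a point of $B$. In both cases it returns the same $\kappa$. Hence $\kappa=1/2$.

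Put $y=z(u'-u)/2$, with $0<\arg y<\pi$ in the initial sector. Note that $(\nu-\frac12)\frac m2=-\frac14$ in both cases. Compare (\ref{w}) with (\ref{v}), using (\ref{collision}) and $\kappa=1/2$. We find a constant $c$ such that
$$a=\tfrac z2(u+u')+(\tfrac12-\nu-\tfrac d2)\log z+c$$
has the following property. On $\epsilon/2\leq|x|\leq\epsilon$, in each closed sector, $v_j+a$ is as close as we wish to the function (\ref{w}) of $A_j$, for both objects $A_j$ labelling that sector. Here we first take $\epsilon$ small and then $z$ large. Give $\cN$ the stability condition $\beta_y\cdot a$ of Lemma \ref{model}. At a point of $B$ we have $\hat gA_j=A_{j+1}$, so this family is $g$-equivariant, and it suffices to consider one sector. There $\im v_j=O(1+|y|)$. So Lemma \ref{glue} applies for small $\epsilon$ and large $z$, and it defines the holomorphic family $\tau_z$.

Let $W$ be $Z^z$ minus the central charge of $\tau_z$. By (R2), we can arrange that $\|W\|_{\tau_z}\leq1/4$ on $\epsilon/2\leq|x|\leq\epsilon$. By Theorem \ref{stein}, $\log\|W\|_{\tau_z}$ is subharmonic in $x$. At a point of $\Sigma$, the bound therefore holds on the whole polydisc.

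At a point of $B$, this function is single-valued on $0<|q|\leq\epsilon$ by equivariance. For small $y$ of bounded argument, Lemma \ref{model} shows that the masses for $\beta_y$ are bounded below by a fixed norm on $K_0(\cN)$. By Lemma \ref{boundary} (3), $\log\|W\|_{\tau_z}$ is then bounded above by $O(\log|\log|q||)$ as $q\to0$. So the maximum principle still applies, and the bound holds again.

Thus $\tau_z+W$ is a lift of $Z^z$. At a point of $M^0$ with $\epsilon/2<|x|<\epsilon$, it has $d$-distance less than $\pi$ from $\sigma_z$ for large $z$. This gives (G1). Property (G2) holds on $|x|=\epsilon$ by Lemma \ref{walls}, and inside by the same maximum principle applied to $\partial_aZ^z$.
\end{proof}

\subsection{Extension to all points}

\begin{prop}\label{allgood}
Every point of $M$ and every point of $B$ is good.
\end{prop}

\begin{proof}
We proceed in four steps.

(1) A criterion. Let $f_s\colon\ov\Delta\to M$, $s\in[0,1]$, be a continuous family of holomorphic discs in a coordinate chart. Assume that $f_0(\ov\Delta)$, all $f_s(\partial\Delta)$ and $f_1(\ov\Delta\setminus\{0\})$ consist of good points. Then $p=f_1(0)$ is good.

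Indeed, for $v$ in a small ball, the translates by $v$ of $f_0(\ov\Delta)$ and of all $f_s(\partial\Delta)$ lie in one compact set of good points. For large $z$, Proposition \ref{discs} lifts $Z^z$ along all discs $f_1+v$, continuously in $v$. The values at the centres $p+v$ give a lift on a neighborhood of $p$ which is independent of $z$. It satisfies (G2) by Theorem \ref{stein}. Along $f_1$ the lift agrees with $\sigma_z$ on the boundary. So it agrees with $\sigma_z$ at any given $f_1(x)$, $x\neq0$, for large $z$. This gives (G1).

(2) Points $p\in M\setminus\Sigma$. Use the $u_i$ as coordinates. Near $p$, a point lies outside $M^1$ only if $\im(u-u(p))$ lies in one of finitely many subspaces of $\bbR^n$ of codimension two. Choose $a,b\in\bbR^n$ spanning a plane which meets each of them only in $0$. Put
$$f_s(x)=u(p)+\epsilon\big(xa+\ii(1-s+x^2)b\big).$$
Then $\im(f_s(x)-u(p))$ vanishes only for $s=1$ and $x=0$. So (1) applies, by Lemma \ref{walls}.

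(3) Points $p\in\Sigma$. Let $f_1$ be a small linear disc which meets $\Sigma$ only at its centre $p$. The points of $\Sigma$ which are not simple collisions form a set of real dimension at most $2n-3$. So a general small translate $f_0$ of $f_1$ avoids them. Join $f_0$ to $f_1$ by translates. Then (1) applies, by (2) and Lemma \ref{simple}.

(4) Points of $B$. Write the coordinates of $M$ as $(s,\xi)$, and let $U$ be a ball in $B$ about the given point. Choose a simple collision in $U$. By Lemma \ref{simple}, there are an open $U'\subset U$ and $c\in\bbR$ such that $U'\times\{\re\xi<c+1\}$ is good. Let $3U$ be the concentric closed ball of three times the radius. By (2), (3), compactness and $g$-equivariance, for large $z$ we have a lift satisfying (G1) and (G2) on
$$\Omega=(3U\times\{\re\xi=c\})\cup(U'\times\{\re\xi\leq c\}).$$
Given $s\in U$, choose a linear disc $s(x)$ in $3U$, centred at $s$, whose boundary meets $U'$. Choose $h$ holomorphic on $\Delta$ and continuous on $\ov\Delta$, such that $h(0)=-1$, $\re h\leq0$, and $\re h(x)=0$ whenever $|x|=1$ and $s(x)\notin U'$. For $\re\xi=c$ and $\lambda\geq0$, consider the discs
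$$x\longmapsto(s(x),\ \xi+\lambda h(x)).$$
Their boundaries lie in $\Omega$, and for $\lambda=0$ the whole disc does. By Proposition \ref{discs} they all lift. In particular the rays $\lambda\mapsto(s,\xi-\lambda)$ lift. This gives a lift on $U\times\{\re\xi\leq c\}$. It satisfies (G1) by uniqueness of lifts, and (G2) by Theorem \ref{stein}.
\end{proof}

\subsection{The map $\Phi$}

\begin{thm}\label{lift}
The map $Z$ has a lift $\Phi\colon M\to\Stab(\cD)$, which is a local biholomorphism. On each good set, $\Phi\circ\varphi_z=\sigma_z$ for all large $z$. Moreover, for $a\in\bbC$ and $\alpha\in G$,
\begin{equation}\label{Phi}
\Phi(t+ae)=\Phi(t)\cdot a,\qquad\Phi(\alpha t)=\hat\alpha\,\Phi(t)\cdot\log j_\alpha(t).
\end{equation}
\end{thm}

\begin{proof}
In the Dynkin and domestic cases, let $V$ be the preimage in $M$ of a small polydisc about the origin of $\ov M$. In the tubular case, let $V$ be a small polydisc about any fixed point of the Euler flow in $M$. Then $V$ is good by Proposition \ref{allgood}, and $\varphi_aV\subset V$ for $0<a\leq1$.

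For $a\in[\frac12,1]$, both $\sigma^V_z\circ\varphi_a$ and $\sigma^V_{az}$ lift $Z^{az}$. For large $z$ they agree at a chosen point of $V\cap M^0$, for all these $a$. So they agree on $V$. Hence the maps $\sigma^V_z\circ\varphi_z^{-1}$, for large $z$, patch to a lift $\Phi$ of $Z$ on $\bigcup_z\varphi_zV$. It satisfies $\Phi(\varphi_zt)=\sigma_z(t)$ for $t\in M^0$ and large $z$.

In the Dynkin and domestic cases this union is $M$. In the tubular case such unions are convex and cover $M$, and the lifts agree on the overlaps by the last property. The remaining assertions follow from (P1), (\ref{equiv}) and uniqueness of lifts.
\end{proof}

\section{Uniformization of the stability manifold}

In this section we show that $\Phi$ is bijective, and then describe the action of the degree shifts.

\subsection{Properness}

We measure the size of a stability condition in an invariant way. Let ${\rm gd}(\sigma)$ be the supremum of $\theta^+_\sigma(F)-\theta^+_\sigma(E)$ over semistable $E,F$ with $\Hom(E,F)\neq0$. This is $\pi$ times the global dimension of \cite{IQ}. Let $\mu_1(\sigma)$ be the least mass of a nonzero object. Let $\mu_n(\sigma)$ be the least number $\mu$ such that the objects of mass at most $\mu$ span $K\otimes\mathbb Q$. Put
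$$N(\sigma)={\rm gd}(\sigma)+\log\big(\mu_n(\sigma)/\mu_1(\sigma)\big).$$
This function is invariant under $\Aut(\cD)$ and $\bbC$, and it is $4$-Lipschitz by Lemma \ref{local}. It is finite at $\sigma_z(t)$, hence on the component containing $\Phi(M)$.

\begin{lem}\label{size}
Let $(t^k)$ be a sequence in $\{t_0=0\}\subset M$ such that $N(\Phi(t^k))$ is bounded. In the tubular case assume also that $\re\xi\leq-c<0$ on the sequence. Then a subsequence converges in $M/\langle g\rangle$.
\end{lem}

\begin{proof}
Let $D(t)$ be the diameter of the set of critical values. For $t\in M^0$ we claim that
\begin{equation}\label{growth}
N(\sigma_z(t))\geq zD(t)/n-o(z).
\end{equation}
Indeed, $\log(\mu_n/\mu_1)=z(\max\re u_i-\min\re u_i)+O(1)$. Also, $\cD$ is indecomposable, so there is a nonzero morphism, of bounded degree, across the largest gap between the $\im u_i$. This gives ${\rm gd}\geq z(\max\im u_i-\min\im u_i)/n-O(1)$, and the claim follows.

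Now let $s\in B$ be a simple collision. Then (\ref{growth}) also holds at $t=(s,\xi)$ as $z\to\infty$ and $q\to0$, at any relative speed. To see this, we may assume that $\arg q$ is bounded. We may also replace $\sigma_z$ by the family $\tau_z$ from the proof of Lemma \ref{simple}, which is at bounded distance. Here $y=o(z)$. By Lemma \ref{model}, the $\im v_j$ and $\log\mu_1(\beta_y)$ are $O(1+|y|)$. So the argument above applies, with $\cN$ as one block.

Suppose that $(t^k)$ is unbounded in $\ov M$. Passing to a subsequence, we write $t^k=\varphi_{z_k}(p^k)$, where $z_k\to\infty$ and $p^k$ converges in $\ov M$ to a point $p$ which is not fixed by the flow. Then $D(p)>0$ by Lemma \ref{boundary} (1). By (G2), $N\circ\sigma_z$ has Lipschitz constant $Cz$ in flat coordinates on a good neighborhood of $p$, with $C$ independent of $z$.

If $p\notin B$, we may assume that $p^k\to p$ in $M$. Choose $t\in M^0$ with $C|t-p|<D(t)/2n$. Then (\ref{growth}) gives $N(\sigma_{z_k}(p^k))\to\infty$. If $p\in B$, write $p^k=(s^k,\xi^k)$. Choose a simple collision $s\in B$ with $C|s-p|<D(s)/2n$, and compare $p^k$ with $(s,\xi^k)$. The conclusion is the same. Both cases contradict the assumption.

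So a subsequence converges in $\ov M$. Suppose that the limit lies in $B$. Take a good neighborhood of the origin of $\ov M$ and a simple collision $s\in B$ in it. Fix $z$ so large that the points $\varphi_z^{-1}(t^k)=(s^k,\xi^k)$ eventually lie over this neighborhood. By (G2), $\Phi(t^k)$ stays at bounded distance from $\tau_z(s,\xi^k)$. For the latter $y\to0$, so $\mu_n/\mu_1\to\infty$ by Lemma \ref{model}. This is again a contradiction.
\end{proof}

\begin{prop}\label{proper}
The map $\Phi$ is proper.
\end{prop}

\begin{proof}
Assume that $\Phi(t^k)$ converges. In the tubular case, by (P5) there is $c>0$ such that every $G$-orbit meets $\{\re\xi\leq-c\}$. By (\ref{Phi}) and Lemma \ref{size}, after passing to a subsequence we have
$$t^k=\alpha_k(p^k)+a_ke,\qquad\alpha_k\in G,\quad a_k\in\bbC,$$
with $(p^k)$ convergent in $M$. Then $\Phi(t^k)=\hat\alpha_k\Phi(p^k)\cdot a'_k$ for some $a'_k\in\bbC$. Comparing the values of $\mu_1$, we see that $\re a'_k$ is bounded.

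So for each object $E$, the mass of $\hat\alpha_kE$ at $\Phi(t^k)$ is bounded. By the support property, the classes $\alpha_k[E]$ lie in a finite set. The map $G\to\Aut(K)$ has finite kernel; in the domestic case this holds because $g$ acts with infinite order. Hence we may assume that $\alpha_k=\alpha$ is constant. Then $\Phi(t^k)=\Phi(\alpha p^k)\cdot a_k$, so $(a_k)$ is bounded. Thus $(t^k)$ has a convergent subsequence.
\end{proof}

\subsection{Connectedness}

In the Dynkin and domestic cases the next result is known \cite{QW,OW}. We give an argument which includes the tubular case.

\begin{prop}\label{connected}
The manifold $\Stab(\cD)$ is connected.
\end{prop}

\begin{proof}
We first show that the phases of stable objects are not dense if $\sigma$ is general. A stable object is a shift of a module or sheaf with endomorphism ring $\bbC$. So its class $v$ has $\chi(v,v)\leq1$, and it lies in one of finitely many cosets of the radical. We may assume that $Z$ is injective on the real span of the radical. In the Dynkin and domestic cases, the phases then have at most one accumulation point modulo $\bbZ$.

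In the tubular case let $\bar v$ be the average of $v$ under the Coxeter transformation. It lies in the rational span of the radical, on which $\chi$ is alternating and nondegenerate. It is nonzero for the class of a nonzero sheaf. Choose a stable $E$ whose class $v$ is not in the radical. For general $Z$, the numbers $Z(v)$ and $Z(\bar v)$ are linearly independent over $\bbR$.

Let $F$ be stable with phase close to that of $E$, and with large class $v'$. Then
$$\chi(v',v)=\chi(\bar v',\bar v)+O(1),\qquad\chi(v,v')=-\chi(\bar v',\bar v)+O(1).$$
The number $\chi(\bar v',\bar v)$ is large, and its sign does not depend on $F$. Since $\coh\bbX(\bfp)$ is hereditary, there is an integer $l$, of parity independent of $F$, with
$$\Hom(F,E[l])\neq0\qquad\text{and}\qquad\Hom(E,F[1-l])\neq0.$$
This forces $l=1$ if the phase of $F$ is larger than that of $E$, and $l=0$ if it is smaller. So on one side of the phase of $E$ only finitely many classes occur, and there is a gap.

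After a rotation, the heart of $\sigma$ therefore has finite length. Its simple objects are dual to the summands of a silting object \cite{KY}, and these summands can be ordered into a full exceptional collection \cite[Section 3]{AI}. So the simple objects also form a full exceptional collection $(S_1,\dots,S_n)$. The hearts generated by $S_1[a_1],\dots,S_n[a_n]$, with $a_1\geq\dots\geq a_n$, are connected by simple tilts; compare \cite[Section 3]{Ma}. Hence $\sigma$ is connected to the stability conditions glued from the $S_i$ with widely separated arguments. The block of rank two in the proof of Lemma \ref{walls} connects these to the corresponding ones for a mutated collection. Now the result follows from (D1).
\end{proof}

\subsection{Main theorem}

\begin{thm}\label{main}
The map $\Phi\colon M\to\Stab(\cD)$ is a biholomorphism.
\end{thm}

\begin{proof}
By Theorem \ref{lift} and Propositions \ref{proper} and \ref{connected}, $\Phi$ is a finite covering of $\Stab(\cD)$. Since $M$ is contractible, it is the universal covering. A nontrivial finite group cannot act freely on a contractible manifold. So the covering has degree one.
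\end{proof}

\subsection{Degree-shift actions}

Finally we return to the actions studied in \cite{CLRZ}.

\begin{prop}\label{shifts}
Let $\bbX(\bfp)$ be domestic or tubular with three weights, and let $H$ be a finite subgroup of $\bbL(\bfp)$. Under $\Phi$, the group $H$ acts on $M$ by automorphisms of the Frobenius structure. Consequently $\Stab(\cD)^H$ is cut out by affine linear equations in flat coordinates. If $r$ is the rank of $K^H$, it is biholomorphic to $\bbC^r$ in the domestic case, and to $\bbC^{r-1}\times\bbH$ in the tubular case.
\end{prop}

\begin{proof}
We claim that each $h\in H$ acts on $K$, up to sign, as some $\alpha\in G$ of finite order with $j_\alpha=1$. In the tubular case this follows from (P5), since $h$ acts trivially on the radical.

In the domestic case consider $G\to\Aut(K,\chi)/\{\pm1\}$. By (D2), (\ref{Phi}) and Theorem \ref{main}, an element of the kernel is a translation along $e$. It fixes the coordinate $s_0$, so it is trivial. Near a simple collision in $B$, the autoequivalence $\hat g$ sends $A_j$ to $A_{j+1}$ and fixes the other $n-2$ objects. The class $\delta=[A_1]-[A_0]$ generates the radical, so $g$ acts as $v\mapsto v+\chi(v,\delta)\delta$. This is the action of the degree shift by $\vec c$. By (D2), $\langle g\rangle$ has the same finite index in both groups. So the map is an isomorphism, and the claim follows.

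By (\ref{Phi}), $h\circ\Phi$ and $\Phi\circ\alpha$ differ by a shift. The shift is trivial, since $h$ and $\alpha$ have finite order. Now $\alpha$ preserves the unfolding and preserves $\zeta$ up to sign. So it is a Frobenius automorphism, and it is affine in flat coordinates. The fixed locus of a finite group of affine maps of the convex set $M$ is a nonempty affine section. Its dimension is $r$ by (P1). In the tubular case it contains the half-plane of fixed points of the Euler flow. This completes the proof.
\end{proof}

\end{document}
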